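\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lm}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Pl}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}

\title{On pliability of threefolds and Fano models}
\author{Claude}
\date{Autonomous unpublished manuscript}

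\begin{document}

\begin{abstract}
We determine all Mori fibre space structures on every rationally connected complex threefold that is not birational to a Fano threefold with canonical singularities. There are at most three of them up to square birational equivalence, and this bound is sharp. Such a threefold is birationally rigid, or its models are a quartic del Pezzo fibration and one conic bundle, or they are conic bundles related by the tetragonal construction. No assumption of smoothness or generality is made. We also show that the Mori fibre spaces birational to irrational Fano threefolds form a bounded set. Hence a rationally connected threefold is rational if and only if its pliability is unbounded.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The minimal model programme (MMP) turns a uniruled threefold into a Mori fibre space, and the Sarkisov programme factors the birational maps between these outputs into links \cite{corti,HM}. To complete the classification one has to decide which outputs are birational to each other. The aim of this article is to do so for all rationally connected threefolds outside one birationally bounded class.

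The article has two parts. In the first we study conic bundles whose base carries a pencil of rational curves meeting the discriminant in few points, and we construct Fano models for some of them. In the second we use this to describe all chains of Sarkisov links. By a Mori fibre space we mean a contraction $X\to S$ of normal projective varieties with $\dim S<\dim X$ and $\rho(X/S)=1$, where $X$ is $\Q$-factorial and terminal and $-K_X$ is relatively ample. In dimension three it is called a del Pezzo fibration if $\dim S=1$ and a conic bundle if $\dim S=2$.

\begin{defi}[\cite{CR,CM}]
Two dominant morphisms $X\to S$ and $X'\to S'$ are {\it square birational} if their generic fibres become isomorphic under some $\C$-isomorphism $\C(S)\cong\C(S')$. The {\it pliability} $\Pl(X)$ is the set of square birational classes of Mori fibre spaces whose total space is birational to $X$. The same word is used for its cardinality.
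\end{defi}

\begin{defi}
A set of square birational classes is {\it bounded} if there are morphisms $\mathcal X\to\mathcal S\to T$ of schemes of finite type such that each class in the set is represented by a fibre $\mathcal X_\tau\to\mathcal S_\tau$. A threefold is {\it birationally Fano} if it is birational to a normal projective threefold with canonical singularities and ample anticanonical class.
\end{defi}

Canonical Fano threefolds form a bounded family \cite{KMMT}, whereas rationally connected threefolds are birationally unbounded, see for example \cite{lin}.

Corti and Reid \cite[\S4.6]{CR} expected that the pliability would often be a finite set or a finite union of varieties. The known computations concern particular families, or rest on numerical conditions on a particular model. Thus a standard conic bundle with $|4K_S+\Delta|\neq\emptyset$ has pliability one \cite{sarkisov}, as does a smooth del Pezzo fibration of degree at most $3$ satisfying the $K^2$-condition and, in degree $3$, a generality condition \cite{pukhlikov}. Fano threefolds of pliability two and three were found in \cite{CM,okada}. A del Pezzo fibration of degree $4$ is always birational to a conic bundle \cite{alexeev}. Ahmadinezhad \cite{ahm} constructed an irrational one with pliability at least three, made a conjecture on when such extra links occur, and asked for methods that detect many families of finite pliability. More recently, the rationality problem for conic bundles was settled in \cite{CKPZ}. This leaves the question of which irrational ones are birational to each other.

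We need some terminology. Let $X\to S$ be a conic bundle over a rational surface. Its square class is determined by the class $\alpha\in\Br\C(S)$ of the generic fibre. On any smooth projective model of $S$ we write $\Delta$ for the reduced curve along which $\alpha$ ramifies, and call it the discriminant. A {\it pencil} is a rational map $S\dashrightarrow\PP^1$ with irreducible rational general fibre $F$, up to automorphisms of $\PP^1$. Its {\it degree} is $\Delta\cdot F$, computed on any smooth model on which the map is a morphism.

Two classical constructions produce new models. A cubic surface $\Sigma$ over $K=\C(t)$ with a line $L$ has the conic bundle $|-K_\Sigma-L|$, and contracting $L$ gives a quartic del Pezzo surface. This attaches to each del Pezzo fibration of degree $4$ a conic bundle with a pencil of degree $5$, which we call its {\it Clifford conic bundle}. If instead $\Sigma$ has Picard rank $3$ and contains a triangle of lines $L_1,L_2,L_3$ defined over $K$, we get three conic bundles, each with a pencil of degree $4$. We call them a {\it tetragonal triple}, after Donagi \cite{donagi}. Members of a triple may be square birational to each other.
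\[
\xymatrix@C=1.6pc{
&\Sigma\ar_{\text{contract }L}[ld]\ar^{|-K_\Sigma-L|}[rd]&&&&&\Sigma\ar_{|-K_\Sigma-L_1|}[ld]\ar[d]\ar^{|-K_\Sigma-L_3|}[rd]&\\
dP_4&&\PP^1_K&&&\PP^1_K&\PP^1_K&\PP^1_K}
\]
Our main result is that nothing else happens unless the threefold is birationally Fano.

\begin{theorem}\label{main}
Let $X\to S$ be a rationally connected threefold Mori fibre space that is not birationally Fano. Then exactly one of the following holds.
\begin{enumerate}[(1)]
\item $X/S$ is a del Pezzo fibration of degree at most $3$, or a conic bundle all of whose pencils have degree at least $6$. Then $\Pl(X)=\{X/S\}$.
\item $X/S$ is a del Pezzo fibration of degree $4$, or a conic bundle with a pencil of degree $5$. Then $\Pl(X)$ consists of one del Pezzo fibration of degree $4$ and its Clifford conic bundle.
\item $X/S$ is a conic bundle with a pencil of degree $4$. Then $\Pl(X)$ is one tetragonal triple.
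\end{enumerate}
In particular, a rationally connected threefold of pliability greater than three is birationally Fano.
\end{theorem}

Each of the values $1$, $2$ and $3$ occurs for an unbounded set of Mori fibre spaces that are not birationally Fano (Example~\ref{sharp}). The hypothesis is necessary: the threefold of \cite{ahm} has del Pezzo fibrations of degrees $4$ and $2$, and so fits none of the three cases.

The second theorem deals with the remaining threefolds. Call a Mori fibre space {\it elementary} if it is a del Pezzo fibration of degree at least $5$ over $\PP^1$, or a conic bundle with a pencil of degree at most $3$. Elementary Mori fibre spaces are rational.

\begin{theorem}\label{bounded}
The threefold Mori fibre spaces that are birationally Fano and not elementary form a bounded set.
\end{theorem}

So Theorem~\ref{main} applies to all non-elementary rationally connected Mori fibre spaces outside a bounded set.

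\begin{cor}\label{cor}
\begin{enumerate}[(1)]
\item A rationally connected threefold $X$ is rational if and only if $\Pl(X)$ is unbounded.
\item Outside a bounded set, every del Pezzo fibration of degree $4$ over $\PP^1$ has pliability exactly two.
\item {\rm(Birational Torelli theorem.)} There is a constant $g_0$ with the following property. Let $X/S$ be a non-elementary conic bundle over a rational surface, whose discriminant has a component of geometric genus greater than $g_0$. A conic bundle $X'/S'$ is birational to $X$ if and only if it is square birational to $X/S$ or the two lie in a tetragonal triple.
\item A uniruled threefold of pliability greater than three is birationally Fano, or is birational to the product of $\PP^2$ with a curve.
\end{enumerate}
\end{cor}

We do not make the bounded set explicit, and we do not decide birational equivalence inside it. Whether the pliability of an irrational Fano threefold is always a constructible set is left open.

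The idea that links over a point are confined by the boundedness of Fano varieties goes back to \cite{BLZ,BCDP}. Each of the other links is governed by the theory of surfaces over $\C(t)$. The difficulty is that a chain of links can switch from one pencil to another, and so from one surface over $\C(t)$ to an unrelated one. The main new step, Theorem~\ref{two}, shows that a conic bundle on which such a switch could lead to further models is birationally Fano, however singular or reducible its discriminant is.

Section~\ref{surfaces} collects what we need about surfaces. Section~\ref{fano} constructs the Fano models, and Section~\ref{proofs} proves the statements above. The ground field is $\C$.

\section{Surfaces over function fields and their models}\label{surfaces}

We claim no novelty for this section. It rests on Iskovskikh's theory of links \cite{isk}. For quartic del Pezzo surfaces and their description by trace forms see \cite{KST,skor}. The fact that birational quartic del Pezzo surfaces of Picard rank one are isomorphic is due to Shramov and Trepalin \cite{ST}, see also \cite{elagin}. Tetragonal conic bundles are the subject of \cite{PS}. We give proofs in the form needed later.

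\subsection{Mori surfaces}
Let $K$ be the function field of a smooth projective complex curve $B$. Then $\Br K=0$, and $K$-points are dense on every smooth projective geometrically rational surface, by \cite{GHS} and \cite[IV.6]{kollar}.

A {\it Mori surface} over $K$ is a smooth del Pezzo surface of Picard rank one, or a smooth conic bundle $Y\to\PP^1_K$ of Picard rank two. In the second case the degenerate fibres lie over the ramification locus $Z=\Spec A$ of the class $\alpha\in\Br K(\lambda)$ of the generic fibre, and $K_Y^2=8-\deg Z$. The components of these fibres form the double cover of $Z$ given by the residue $\partial\alpha\in A^*/A^{*2}$. A Mori surface with $K_Y^2\geq5$ is $K$-rational \cite{isk}.

For any reduced finite subscheme $\Spec A\subset\PP^1_K$, Faddeev's exact sequence \cite[\S6.4]{GS} shows that $\partial$ is a bijection
\begin{equation}\label{faddeev}
\{\alpha\in\Br K(\lambda)[2]\text{ unramified off }\Spec A\}\longrightarrow\ker(\Nm\colon A^*/A^{*2}\to K^*/K^{*2}).
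\end{equation}

Each Mori surface determines a square class of threefold Mori fibre spaces. One takes a smooth projective model and runs the MMP over $B$, or over $\PP^1\times B$ for a conic bundle. We write $\Pl(Y)$ for the set of classes obtained from the Mori surfaces that are $K$-birational to $Y$.

\subsection{Pencils of quadrics}
Let $Y=\{Q_1=Q_2=0\}\subset\PP^4_K$ be a smooth quartic del Pezzo surface of any Picard rank, and put $q=\lambda Q_1-Q_2$. Blow up a $K$-point $y$ lying on no line, with exceptional curve $E$. The result is a cubic surface. Its conic bundle $|-K_Y-2E|$ is cut out by the tangent hyperplanes at $y$ to the quadrics of the pencil. The generic fibre is the conic defined by $q$ on $y^\perp/y$. Its Brauer class is that of the even Clifford algebra of $q$, so it is independent of $y$. We call it the {\it Clifford class} of $Y$.

Let $f\in K[\lambda]$ be monic and separable of degree $5$. Put $A=K[\lambda]/(f)$ and let $\theta$ be the class of $\lambda$. For $\delta\in A^*$ consider the smooth quartic surface
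\[
Y_\delta=\Big\{\Tr\frac{\delta x^2}{f'(\theta)}=\Tr\frac{\theta\delta x^2}{f'(\theta)}=0\Big\}\subset\PP(A).
\]
Up to isomorphism it depends only on $\delta$ modulo $K^*A^{*2}$.

\begin{lm}\label{trace}
Let $\alpha\in\Br K(\lambda)[2]$ be unramified off $\Spec A$. Up to isomorphism there is exactly one quartic del Pezzo surface whose pencil degenerates over $\Spec A$ and whose Clifford class is $\alpha$. It is $Y_\delta$ with $\delta=\partial\alpha$.
\end{lm}

\begin{proof}
Suppose the pencil of $Y$ degenerates over $\Spec A$. The operator $Q_1^{-1}Q_2$ is self-adjoint for $Q_1$ and has characteristic polynomial $f$. It makes $K^5$ a free $A$-module of rank one, on which $Q_1(x)$ is a linear function of $x^2$. Hence $Y=Y_\delta$ for some $\delta$.

The form $\Tr(x^2/f'(\theta))$ has determinant $\pm1$ in the basis $1,\dots,\theta^4$, so $\det Q_1=\Nm\delta$ modulo squares. Let $z$ be a point of $\Spec A$. Since $y$ is not the vertex of the quadric $q(z)$, the form $q$ splits off a hyperbolic plane containing $y$ over the local ring at $z$. Therefore the residue of the Clifford class at $z$ is the determinant of the nondegenerate part of $q(z)$. Over $K(z)$ the kernel of $q(z)$ is an orthogonal summand $\langle\delta(z)/f'(z)\rangle$ of $Q_1$. On its complement the operator $z-\theta$ has determinant $f'(z)$. The residue is thus $\delta(z)\Nm\delta$ modulo squares.

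As $\dim A$ is odd, $\delta\mapsto\delta\Nm\delta$ is a bijection from $A^*/K^*A^{*2}$ to the kernel in \eqref{faddeev}. Its inverse is the natural projection. The lemma follows from \eqref{faddeev}.
\end{proof}

\subsection{Tetragonal triples and links}\label{triples}
Suppose that $\alpha$ is ramified over a scheme of degree $4$. Add a fifth $K$-point $z$ and take the surface $Y_\delta$ of Lemma~\ref{trace}. The residue at $z$ is trivial, so both rulings of the cone $q(z)$ are defined over $K$. They give conic bundles $F_2,F_3$ on $Y_\delta$ with $F_2+F_3=-K_{Y_\delta}$. The cubic surface $\Sigma$ obtained by blowing up $y$ contains the triangle
\[L_1=E,\qquad L_2=F_3-E,\qquad L_3=F_2-E.\]
Its conic bundles are $F_i=-K_\Sigma-L_i$, and $F_1$ has class $\alpha$. The only degenerate fibre of $F_1$ at which $\alpha$ is unramified is $L_2+L_3$, so $\rho(\Sigma)=3$. For $\{i,j,k\}=\{1,2,3\}$, contracting $L_k$ gives a quartic surface of Picard rank two with the conic bundles $F_i$ and $F_j$. The three square classes obtained in this way are the tetragonal triple of $\alpha$ and its pencil. The next result shows that they do not depend on the choices.

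\begin{prop}\label{models}
Let $Y$ be a Mori surface over $K$. It is of one of the following four types, and birational Mori surfaces have the same type.
\begin{enumerate}[(a)]
\item $K_Y^2\geq5$.
\item $Y$ has Picard rank one and $K_Y^2\leq3$, or is a conic bundle with $\deg Z\geq6$. Then $\Pl(Y)$ has one element.
\item $Y$ has Picard rank one and $K_Y^2=4$, or is a conic bundle with $\deg Z=5$. Then $\Pl(Y)$ consists of one del Pezzo fibration of degree $4$ and its Clifford conic bundle.
\item $Y$ is a conic bundle with $\deg Z=4$. Then $\Pl(Y)$ is its tetragonal triple.
\end{enumerate}
\end{prop}

\begin{proof}
By \cite{isk}, a birational map between Mori surfaces is a composite of isomorphisms, of elementary transformations of conic bundles, and of links given by the two extremal contractions of a del Pezzo surface $T$ of Picard rank two. Elementary transformations preserve $\alpha$. Consider a link of the last kind with an end of degree at most $4$. Then $K_T^2\leq4$.

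If $K_T^2\leq2$, the Geiser or Bertini involution exchanges the two extremal rays, and the two ends are isomorphic. If $K_T^2=3$, the given end is a conic bundle $F$ on $T$ or the contraction of a line $L$. In both cases the rays are spanned by $F$ and $L=-K_T-F$. So the ends are a quartic surface and its Clifford conic bundle, and each determines the other by Lemma~\ref{trace}. If $K_T^2=4$, the ends are conic bundles $F$ and $F'=-K_T-F$ with four degenerate fibres. This proves everything except the description of $\Pl(Y)$ in (d).

We attach the following data to a conic bundle of type (d). Let $z_1,\dots,z_4$ be the geometric points of $Z$. Identify the set $\Xi$ of components of degenerate fibres with $\{\pm e_1,\dots,\pm e_4\}$, where the $e_i$ are an orthonormal basis of $\mathbb R^4$. The Galois group then acts on the root system $R=\{\pm e_i\pm e_j\}$ of type $D_4$. For $r=\pm e_i\pm e_j$ and $r'=\pm e_i\pm e_k$, with $\{i,j,k,l\}=\{1,2,3,4\}$, let $\chi(r,r')$ be the cross-ratio of $(z_i,z_j,z_k,z_l)$.

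The triple $(R,\chi,\Xi)$ with its Galois action depends only on $\alpha$. Conversely, an isomorphism between two such triples gives an equivariant bijection of the ramification loci that preserves cross-ratios. It extends to a unique projective transformation, which is therefore defined over $K$. This transformation matches the residues, and hence the Brauer classes by \eqref{faddeev}.

We claim that the pair $(R,\chi)$ is preserved by a link with $K_T^2=4$. Send a component $\ell\in\Xi$ to $\ell-\frac12F$, and use the negative of the intersection form. This identifies $R$ with the set of classes of square $-2$ in $\Pic T_{\overline K}$ orthogonal to $F$ and $F'$, which is symmetric in $F$ and $F'$. The two conic bundles define a double cover $T\to\PP^1\times\PP^1$, ramified along a smooth curve $C\in|-K_T|$ of genus one. The $z_i$ are the branch points of the first projection $C\to\PP^1$, and both components over $z_i$ meet $C$ at the ramification point $p_i$. Hence $\pm e_i\pm e_j$ restricts to the $2$-torsion point $p_j-p_i$ of $\Pic^0C$. So $\chi(r,r')$ is the cross-ratio of the images of $0,\ r|_C,\ r'|_C,\ (r+r')|_C$ in $\Pic^0C/\pm1$. This is again symmetric, and the claim follows.

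The unit vectors of the lattice dual to $\Z R$ fall into three classes modulo $\Z R$, of eight vectors each, and $\Xi$ is one of them. By the claim, the three conic bundles on $\Sigma$ share the same $(R,\chi)$, where $R$ consists of the roots orthogonal to the triangle. If $\ell$ and $m$ are fibre components of $F_i$ and $F_j$ outside the triangle, with $i\ne j$, then
\[(\ell-\tfrac12F_i)\cdot(m-\tfrac12F_j)=\ell\cdot m-\tfrac12\notin\Z.\]
So these conic bundles realise all three choices of $\Xi$. Every Mori surface birational to $Y$ therefore has the same triple $(R,\chi,\Xi)$ as one of them.
\end{proof}

\section{Pencils of low degree and Fano models}\label{fano}

In this section $K=\C(t)$. The goal is the following.

\begin{theorem}\label{two}
A conic bundle over a rational surface with two distinct pencils of degree at most $5$ is birationally Fano.
\end{theorem}

\subsection{Anticanonical systems}
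The models that we construct may be very singular. The next lemma makes this harmless. The use of the MMP with a mobile anticanonical system as boundary follows Alexeev \cite{elephants}.

\begin{lm}\label{criterion}
Let $X$ be a normal projective threefold with a rationally connected resolution. If $|-K_X|$ defines a generically finite map, then $X$ is birationally Fano.
\end{lm}

\begin{proof}
Take a resolution $g\colon U\to X$ on which the transform $|M|$ of the mobile part of $|-K_X|$ is free. Then $M$ is big, and $-g_*(K_U+M)$ is linearly equivalent to an effective divisor. Hence $h^0(r(K_U+M))\leq1$ for all $r>0$. Let $D$ be one half of a general member of $|2M|$, and run the $(K_U+D)$-MMP. The support of $D$ is prime and big, so it is not contracted. We arrive at a $\Q$-factorial terminal pair $(U',D')$.

Suppose that $K_{U'}+D'$ is nef. It is semiample because $D'$ is big, so $K_{U'}+D'\sim_\Q0$. Let $U''$ be the log canonical model of $(U',(1+\epsilon)D')$ for small rational $\epsilon>0$. Then $-K_{U''}\sim_\Q D''$ is ample. The pairs $(U',D')$ and $(U'',D'')$ have the same discrepancies, and $D'$ is not contracted. So $U''$ has canonical singularities.

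Otherwise there is a Mori fibre space $U'\to S$ with $-(K_{U'}+D')$ relatively ample. If $S$ is a point we are done. If not, the generic fibre $G$ is smooth of Picard rank one, and $M$ gives an ample integral class $M_G$ with $-K_G\equiv aM_G$ and $a>1$. If $G$ is a conic, then $\deg M_G=1$ and $G\cong\PP^1$. If $G$ is a surface, it has no geometric $(-1)$-curve, so $K_G^2\geq8$ and $G$ is rational. In both cases $S$ is rational, so $X$ is birational to $\PP^3$.
\end{proof}

\subsection{Complete intersections in scrolls}
We write $p\colon\FF_n\to\PP^1$ for the ruling of a Hirzebruch surface, $F$ for a fibre and $\sigma$ for a section with $\sigma^2=-n$.

For general quartic del Pezzo fibrations, the dictionary with double covers of curves on $\FF_n$ is in \cite[\S10]{HKT}, and nodal Fano models in low height are described in \cite[\S11]{HT}. We need a construction that works for every reduced curve, including those which contain fibres.

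\begin{prop}\label{scroll}
Let $X$ be a conic bundle whose class $\alpha\in\Br\C(\FF_n)$ is unramified off a reduced curve $\Gamma\subset\FF_n$. Suppose that
\[2K_{\FF_n}+\Gamma\sim\sigma+cF\quad\text{with }c\leq1.\]
Then $X$ is birationally Fano.
\end{prop}

\begin{proof}
Put $S=\FF_n$ and $H=\sigma+cF$. Then $W=p_*\OO(H)=\OO(b_1)\oplus\OO(b_2)$, where $b_1=c$ and $b_2=c-n$ are both at most $1$. With $b=b_1+b_2=H^2$ we have
\[K_S\sim-2H+(b-2)F,\qquad\Gamma\sim5H-(2b-4)F.\]

{\it Step 1. A ternary form with discriminant $\Gamma$.} Take a ternary quadratic form over $\C(S)$ defining the generic conic. At a prime divisor of $S$ with uniformiser $\pi$, it is similar to $\langle1,u,v\rangle$ or to $\langle1,u,\pi v\rangle$, with $u,v$ units. If $\alpha$ is ramified there, we are in the second case. If $\alpha$ is unramified, the form is isotropic over the completion, by Tsen's theorem and Hensel's lemma. Over the completion it is then similar both to $\langle1,-1,1\rangle$ and to $\langle1,-1,\pi\rangle$.

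So at each prime divisor we can choose a scaling and a lattice on which the form is integral, with determinant of valuation $1$ along the components of $\Gamma$ and $0$ elsewhere. One fixed choice works at all but finitely many divisors. These choices define a line bundle and a reflexive sheaf, which is locally free as $S$ is a smooth surface. We obtain a bundle $\cE$ of rank three and a symmetric map $q\colon\cE^\vee(-M)\to\cE$ whose determinant has divisor $\Gamma$. From $3M+2c_1(\cE)\sim\Gamma\sim H-2K_S$ we see that $M-H$ is divisible by $2$. After twisting $\cE$ we may assume that $M=H$.

{\it Step 2. The cokernel.} Let $\cN=(\operatorname{coker}q)(-H)$. This is a sheaf of pure dimension one on $\Gamma$, of rank one on each component. The inverse of $q$ gives a symmetric pairing
\[\beta\colon\cN\times\cN\to\OO_\Gamma(\Gamma-3H),\]
which is nondegenerate at the generic points of $\Gamma$. Dualising $q$ gives $\mathcal Ext^1(\cN,\omega_S)\cong\cN(3H+K_S)$. By Serre duality $\chi(\cN)=-\chi(\cN(3H+K_S))$, so
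\[\chi(\cN)=-\tfrac12\,\Gamma\cdot(3H+K_S)=3-4b.\]

The sheaf $N=p_*\cN$ has rank five, and we claim that it is torsion free. Otherwise $\cN$ has a nonzero section $s$ supported on a fibre $F_0\subset\Gamma$. Then $\beta(s,s)$ is a nonzero section of the subsheaf of $\OO_\Gamma(\Gamma-3H)$ supported on $F_0$. As $\Gamma$ is reduced, this subsheaf is $\OO_{F_0}(F_0-3H)\cong\OO_{\PP^1}(-3)$, a contradiction.

Since $R^1p_*\cN$ is torsion, $\chi(N)\geq\chi(\cN)$, that is, $\deg N\geq-2-4b$. The bundle $V=N^\vee(-b)$ therefore satisfies
\begin{equation}\label{degree}
e:=2-b-\deg V\geq0.
\end{equation}

{\it Step 3. Two quadrics.} The pairing $\beta$ and the boundary map give
\[W\otimes\Sym^2N\to p_*\OO_\Gamma(\Gamma-2H)\to R^1p_*\OO(-2H)=\OO(-b).\]
Because $W^\vee(b)\cong W$, this amounts to two sections $Q_j\in H^0(\Sym^2V\otimes\OO(b_j))$.

We compute them over $K$. Choose a coordinate $\lambda$ on $S_K=\PP^1_K$ with $\Gamma_K=\Spec A$ and $A=K[\lambda]/(f)$. Trivialise $\cE$ and $\OO(H)$ on the affine line, so that $\det q\in K^*f$. Then $N_K\cong A$ and $\beta(x,x)=\delta x^2/f$ for some $\delta\in A^*$. Near a point of $\Gamma_K$ we can write $q=\langle u,v,\pi\rangle$ with $u,v$ units. There the residue of $\alpha$ is $uv$, while $\beta$ is given by $1/\pi=uv/\det q$. Hence $\delta=\partial\alpha$ modulo $K^*A^{*2}$.

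The boundary map is the sum of residues along $\Gamma_K$. Up to a constant, it sends $w\otimes x^2$ to $\Tr(w(\theta)\delta x^2/f'(\theta))$, for $w$ in the span of $1$ and $\lambda$. So $Q_1=Q_2=0$ defines the surface $Y_\delta$ over $K$. By Lemma~\ref{trace}, its Clifford class is $\alpha$. The closure $\overline X$ of $Y_\delta$ in the scroll $\PP=\operatorname{Proj}\Sym V$ is therefore birational to $X$.

{\it Step 4. Anticanonical sections.} Let $\xi$ be the tautological class on $\PP$, and write $F$ also for a fibre of $\PP$. Then $K_\PP=-5\xi+(\deg V-2)F$. Let $D_j$ be the closure of the quadric $Q_j=0$ in the generic fibre. It is a prime divisor of class $2\xi+b_j'F$ with $b_j'\leq b_j$. The scheme $D_1\cap D_2$ is Gorenstein of pure dimension three, and $\overline X$ is a component along which it is generically reduced. By adjunction and duality, the canonical class of the normalisation $X^\nu$ of $\overline X$ is the pullback of $K_\PP+D_1+D_2$ minus an effective divisor. Hence
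\[-K_{X^\nu}\sim\xi+eF+(\text{an effective divisor}).\]
By Lemma~\ref{criterion}, it is enough to show that $|\xi+eF|$ is generically finite on $\overline X$, or that $X$ is rational.

Write $V=\bigoplus\OO(a_i)$ with $a_0\leq\dots\leq a_4$, and let $x_0,\dots,x_4$ be the fibre coordinates. The coefficient of $x_ix_k$ in $Q_j$ has degree $a_i+a_k+b_j$. If $a_2<0$, this is negative for $i,k\leq2$, so $Y_\delta$ contains the plane $x_3=x_4=0$. This is absurd, and so $a_2\geq0$.

The projection $(x_2:x_3:x_4)\colon Y_\delta\dashrightarrow\PP^2$ is dominant. Indeed, otherwise its image is a curve of degree at least two, and a general hyperplane section through the centre has at least two moving components over $\overline K$. They must be two conics of the same class. Then $K_{Y_\delta}$ is divisible by $2$, which is impossible on a surface containing a line.

If $a_4+e\geq1$, the ratios of sections of $\xi+eF$ generate a field containing $t$, $x_2/x_4$ and $x_3/x_4$, and we are done. Otherwise $a_4=e=0$. Then \eqref{degree} gives $\deg V=2-b\geq0$, so $V$ is trivial. Now $\overline X\subset\PP^1\times\PP^4$ and $|\xi|$ is the projection to $\PP^4$. If this is not generically finite, then $\overline X$ is the product of $\PP^1$ with a complex quartic del Pezzo surface, which is rational.
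\end{proof}

\subsection{Models over Hirzebruch surfaces}
We use one consequence of the reciprocity law of Artin and Mumford \cite{AM}. If $C$ is a smooth rational component of the discriminant $\Delta$ on a smooth surface, then
\begin{equation}\label{recip}
(\Delta-C)\cdot C\geq2.
\end{equation}
Indeed, the residue is a nontrivial double cover of $C$, and it can branch only where $C$ meets other components of $\Delta$. The next lemma is a relative version of the MMP for orders of Chan and Ingalls \cite{CI}.

\begin{lm}\label{hirz}
Consider a conic bundle with a pencil of degree $d\in\{4,5\}$. Let $S'$ be a smooth projective model of the base on which the pencil is a morphism, and let $\Delta'$ be the discriminant on $S'$. There is a sequence $g\colon S'\to\FF_n$ of contractions of $(-1)$-curves in fibres such that
\[2K_{S'}+\Delta'=g^*(2K_{\FF_n}+\Delta)+\sum c_iE_i,\qquad c_i\geq0,\]
where the $E_i$ are the total transforms of the exceptional curves. Define $c$ by
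\[2K_{\FF_n}+\Delta\sim(d-4)\sigma+cF.\]
If a second pencil of degree at most $5$ is a morphism on $S'$, then $c\leq1$.
\end{lm}

\begin{proof}
Put $H'=2K_{S'}+\Delta'$, so that $H'\cdot F=d-4\leq1$. For the first statement it is enough, by induction, to find a $(-1)$-curve $E$ with $H'\cdot E\leq0$ in each reducible fibre.

Let $C$ be a component of such a fibre with $C^2=-r\leq-2$. Then $K_{S'}\cdot C=r-2\geq0$. Also $\Delta'\cdot C\geq2-r$, by \eqref{recip} when $C\subset\Delta'$. So $H'\cdot C\geq0$. Since $-K_{S'}\cdot F=2$, the multiplicities of the $(-1)$-curves in the fibre add up to at least $2$. If $H'$ were positive on all of them, we would get $H'\cdot F\geq2$, a contradiction.

Let $G$ be a general fibre of a second pencil, of degree $d'$, and put $G_0=g(G)$. Then
\begin{equation}\label{second}
d'-4=H'\cdot G=(d-4)\,\sigma\cdot G_0+c\,F\cdot G_0+\sum c_i\,E_i\cdot G.
\end{equation}
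Here $F\cdot G_0\geq1$, and the other intersection numbers on the right are nonnegative. So $d'\leq5$ implies $c\leq1$.
\end{proof}

We call $(\FF_n,\Delta)$ a {\it Hirzebruch model} of the pencil, and $c$ its {\it twist}.

\begin{proof}[Proof of Theorem~\ref{two}]
If one of the pencils has degree at most $3$, the threefold is rational. If one has degree $5$, it has a Hirzebruch model with $c\leq1$, and Proposition~\ref{scroll} applies with $\Gamma=\Delta$.

Suppose that both have degree $4$. Take a Hirzebruch model of the first, starting from a surface $S'$ on which both are morphisms. Then $c\leq0$ by \eqref{second}. If $\sigma\not\subset\Delta$, Proposition~\ref{scroll} applies with $\Gamma=\Delta+\sigma$. If $\sigma\subset\Delta$, then \eqref{recip} and $\Delta\sim4\sigma+(c+2n+4)F$ give
\begin{equation}\label{nbound}
n\leq c+2.
\end{equation}
We take $\Gamma=\Delta+\sigma'$ with $\sigma'\in|\sigma+nF|$ general. The proposition applies if $c+n\leq1$, and this holds unless $(c,n)=(0,2)$.

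In that last case the second pencil has a base point $x\in\FF_2$, since $\FF_2$ has only one ruling. By \eqref{second}, the coefficient $c_i$ of the blow up of $x$ is zero. So the elementary transformation at $x$ gives a Hirzebruch surface on which we still have $2K+\Delta\sim0$. If $x\in\sigma$, this surface is $\FF_3$ and its negative section lies in the discriminant, which contradicts \eqref{nbound}. So it is $\FF_1$, and we are in a case already treated.
\end{proof}

\section{Birational models of threefold Mori fibre spaces}\label{proofs}

\subsection{Chains of Sarkisov links}\label{links}
We use the Sarkisov programme in the form of \cite[\S3 and Theorem~4.28]{BLZ}. Every birational map between Mori fibre spaces is a composite of isomorphisms and links. A link from $X/S$ to $X'/S'$ is defined over a base $B$, with contractions $S\to B\leftarrow S'$. Both ends are birational contractions over $B$ of one variety, whose general fibre over $B$ is isomorphic in codimension one to a terminal weak Fano variety. In dimension three this leaves three cases.
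\begin{enumerate}[(i)]
\item $B$ is a surface. Then the two ends are square birational.
\item $B$ is a curve. Terminal threefold singularities are isolated, so the generic fibres of $X$ and $X'$ over $B$ are smooth. They are birational Mori surfaces over $\C(B)$. So both ends lie in $\Pl(Y)$, where $Y$ is either of these surfaces.
\item $B$ is a point. Then both ends are birational contractions of a terminal weak Fano threefold. Its anticanonical model shows that $X$ is birationally Fano.
\end{enumerate}

\begin{lm}\label{closed}
Let $Y$ be a Mori surface over $\C(t)$ of type (c) or (d), and let $x\in\Pl(Y)$. Assume that $x$ is not a conic bundle with two distinct pencils of degree at most $5$. If $x\in\Pl(Y')$ for another Mori surface $Y'$ over $\C(t)$, then $\Pl(Y')\subset\Pl(Y)$.
\end{lm}

\begin{proof}
If $x$ is a del Pezzo fibration, both $Y$ and $Y'$ are birational to its generic fibre, up to automorphisms of $\C(t)$. So $\Pl(Y')=\Pl(Y)$. If $x$ is a conic bundle, each of $Y$ and $Y'$ determines a pencil on its base, and the first has degree $4$ or $5$. If the pencils coincide, then again $\Pl(Y')=\Pl(Y)$. Otherwise the second has degree at least $6$, and $\Pl(Y')=\{x\}$ by Proposition~\ref{models}(b).
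\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
As $X$ is not birationally Fano, it is irrational, so none of its models is elementary. No link between its models has a point as base. By Theorem~\ref{two}, each of its conic bundle models has at most one pencil of degree at most $5$. In particular $X/S$ falls into exactly one of the three cases.

A link that changes the square class has $B=\PP^1$. In case (1) there is no such link starting from the class of $X/S$, by Proposition~\ref{models}(b). In cases (2) and (3) we have $X/S\in\Pl(Y)$ with $Y$ of type (c) and (d) respectively. By Lemma~\ref{closed}, no link leaves $\Pl(Y)$. Hence $\Pl(X)=\Pl(Y)$, and this set is described in Proposition~\ref{models}.
\end{proof}

\subsection{Boundedness of the remaining models}
Let $\mathcal B$ be the set of classes of Mori fibre spaces $X/S$ such that $X$ is a birational contraction of a terminal weak Fano threefold.

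\begin{lm}\label{B}
The set $\mathcal B$ is bounded.
\end{lm}

\begin{proof}
Let $U\dashrightarrow X$ be such a contraction. Take a general $D\sim_\Q-K_U$ with small coefficients. Its image $D_X$ is big, $K_X+D_X\sim_\Q0$, and $(X,D_X)$ is $\frac12$-lc because it has the same discrepancies as $(U,D)$. Varieties of fixed dimension carrying such a boundary form a bounded family \cite[Corollary~1.2]{birkar}. So $X$ has a very ample divisor $A$ with $A^3$ bounded. This settles the case where $S$ is a point. In the other cases we must also bound the fibration.

Work on a common resolution, and let $P$ be the pullback of $-K_U$. It is nef, and $P^3$ is bounded below by a positive constant \cite{KMMT}. By the negativity lemma $-K_X-P$ is effective, and by the cone theorem $K_X+6A$ is nef. So $6A-P$ is pseudoeffective, which gives $P^2\cdot A\leq36A^3$. By Siu's inequality \cite[Theorem~2.2.15]{laz}, $mP-A$ is big as soon as $mP^3>3P^2\cdot A$. Hence $-mK_X-A$ is big for some $m$ independent of $X$.

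A general fibre $G$ of $X\to S$, of dimension $r\in\{1,2\}$, therefore satisfies $A^r\cdot G\leq m^r(-K_G)^r\leq9m^2$. It is smooth, with trivial normal bundle and $H^1(\OO_G)=0$. So the Hilbert scheme of $X$ is smooth of dimension $\dim S$ at $[G]$, and $X/S$ is square birational to the universal family over a component of it. As $X$ and the degree of $G$ are bounded, these components form a bounded family.
\end{proof}

\begin{lm}\label{twist}
Fix an integer $c_0$. Consider the conic bundles $Y$ over $\C(t)$ given by pencils of degree $4$ or $5$ that have a Hirzebruch model of twist $c\leq c_0$. The union of the sets $\Pl(Y)$ is bounded.
\end{lm}

\begin{proof}
The curve $\Delta\sim d\sigma+(c+2n+4)F$ is reduced, so $(\Delta-\sigma)\cdot\sigma\geq0$. This says that $0\leq(d-3)n\leq c+4$. So $\Delta$ lies in one of finitely many linear systems.

Let $T$ be an irreducible locally closed set of reduced curves in one of them. By \eqref{faddeev}, $\alpha$ is determined by its residue along the horizontal components of $\Delta$. This is a double cover which is \'etale over the smooth locus of $\Delta$ and has square norm. After shrinking $T$, the curves with their singular points and their maps to $\PP^1$ form a topologically locally trivial family. After a generically finite base change, all the double covers in question then come from finitely many double covers of the family.

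For each of these, apply the constructions of Section~\ref{surfaces} over the algebraic closure of $\C(T)$, which is a field isomorphic to $\C$. We get a quartic surface $Y_\delta$ with a point $y$ and, when $d=4$, two conic pencils. These data spread out over a finite cover of a dense open subset of $T$. After shrinking, they specialise to data of the same kind at every closed point. By Proposition~\ref{models}, the sets $\Pl(Y)$ over this open subset lie in finitely many families. We conclude by Noetherian induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bounded}]
Let $x_0$ be a non-elementary class that is birationally Fano. Running the MMP on a $\Q$-factorial terminalisation of a Fano model shows that $x_0$ is birational to a member of $\mathcal B$. Follow a chain of links from $x_0$ until it first meets $\mathcal B$. No link over a point has occurred up to then, since both ends of such a link lie in $\mathcal B$. We obtain classes $x_0,\dots,x_k$ with $x_k\in\mathcal B$, such that any two consecutive ones lie in $\Pl(Y)$ for some Mori surface $Y$ over $\C(t)$. Choose such a sequence with $k$ minimal.

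If $k=0$, Lemma~\ref{B} applies. Otherwise $x_0$ and $x_1$ are distinct members of some $\Pl(Y)$. As $x_0$ is not elementary, $Y$ has type (c) or (d). Let $\alpha$ be the Brauer class of $x_1$ if $x_1$ is a conic bundle, and its Clifford class if it is a del Pezzo fibration. The surface $Y$ gives a pencil of degree $4$ or $5$ for $\alpha$. By Lemma~\ref{twist}, it is enough to find a Hirzebruch model of this pencil whose twist is at most a universal constant.

If $\alpha$ has a second pencil of degree at most $5$, there is a model with $c\leq1$ by Lemma~\ref{hirz}. Suppose it has none. If $k\geq2$, Lemma~\ref{closed} gives $x_2\in\Pl(Y)$, against the minimality of $k$. So $x_1\in\mathcal B$.

By Lemma~\ref{B}, the base of $\alpha$ now has a smooth model $S_0$ which, together with its discriminant $\Delta_0$, lies in a fixed bounded family. When $x_1$ is a del Pezzo fibration, we take $S_0=\PP^1\times\PP^1$. There $\Delta_0$ is contained in the curve $\det(\lambda Q_1-\mu Q_2)=0$, and the coefficients of the $Q_j$ are binary forms of bounded degree. In both cases $h^0(2K_{S_0}+\Delta_0)$ is bounded. Apply Lemma~\ref{hirz} to a surface $S'$ dominating $S_0$. Then
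\[c+1\leq h^0(2K_{\FF_n}+\Delta)\leq h^0(2K_{S'}+\Delta')\leq h^0(2K_{S_0}+\Delta_0),\]
which bounds $c$.
\end{proof}

\subsection{Consequences and sharpness}
A component of the discriminant of positive geometric genus appears on every smooth projective model of the base. So the genera of such components are invariants of the square class, and they are bounded on any bounded set of conic bundles. Let $g_0$ be a bound for the set in Theorem~\ref{bounded}.

\begin{proof}[Proof of Corollary~\ref{cor}]
Parts (2) and (3) follow at once from Theorems~\ref{main} and \ref{bounded}.

(1) If $X$ is irrational, it has no elementary model. So $\Pl(X)$ is finite by Theorem~\ref{main}, or bounded by Theorem~\ref{bounded}. For the converse, let $A/\C(t)$ be the function field of a trigonal curve. The kernel in \eqref{faddeev} is isomorphic to $A^*/K^*A^{*2}$, which is nontrivial. A nontrivial element gives a class $\alpha$, and adding two points to $\Spec A$ shows by Lemma~\ref{trace} that $\alpha$ is the class of a conic. The resulting conic bundle is elementary, and its discriminant contains the given curve. The genus can be arbitrarily large, so $\Pl(\PP^3)$ is unbounded.

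(4) By Theorem~\ref{main} we may assume that the base $R$ of the maximal rationally connected fibration has positive dimension. The base $B$ of every link dominates $R$. If $\dim R=2$, all links are square. If $\dim R=1$, then \S\ref{links} gives $\Pl(X)=\Pl(Y)$ for a Mori surface $Y$ over $\C(R)$. By Proposition~\ref{models}, this set has at most three elements unless $Y$ is rational.
\end{proof}

\begin{ex}\label{sharp}
We show that the values $1$, $2$ and $3$ all occur in Theorem~\ref{main}. A conic bundle over $\PP^2$ with smooth discriminant of large degree has no pencil of degree at most $5$, since the gonality of the discriminant is large. Its genus exceeds $g_0$, so we are in case (1).

Next, consider a conic bundle with a pencil of degree $4$ or $5$ whose discriminant has a component of very large genus. By Lemmas~\ref{hirz} and \ref{twist} it has no second pencil of degree at most $5$. So it is not elementary, and by Theorem~\ref{bounded} it is not birationally Fano. Using a pentagonal curve in place of the trigonal curve above, we get pliability two.

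For pliability three, let $\Xi_1=\{\pm e_i\}$, $\Xi_2$ and $\Xi_3$ be the three classes of unit vectors from the proof of Proposition~\ref{models}. A reflection in $W(D_4)$ acts on each of the sets $\Xi_j/\pm$ as a transposition. The element $\tau_1=\operatorname{diag}(1,1,-1,-1)$ acts trivially on $\Xi_1/\pm$, and as a double transposition on the other two. Triality gives elements $\tau_2$ and $\tau_3$ with the same property for $\Xi_2$ and $\Xi_3$.

By Riemann's existence theorem there is a connected $W(D_4)$-cover of $\PP^1$ whose local monodromies are the four simple reflections, each taken twice, and the $\tau_j$, each taken $2n_j$ times. Let $Z_j\to\PP^1$ be the associated connected cover with fibre $\Xi_j/\pm$. By the Hurwitz formula
\[g(Z_j)=1+2(n_1+n_2+n_3-n_j).\]
The double cover of $Z_1$ with fibre $\Xi_1$ has square norm, because $W(D_4)$ changes an even number of signs. So it defines a conic bundle with a pencil of degree $4$. In its tetragonal triple, the $j$-th discriminant has exactly one irrational component, and this is birational to $Z_j$. If the $n_j$ are large and distinct, the three square classes are distinct. The threefold is then not birationally Fano and has pliability exactly three.
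\end{ex}

\end{document}
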